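# A Universal Non-Affine Scaling Limit for Critical Multivariate Hawkes Processes with Saturation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a mean-field network of $d$ nonlinear Hawkes processes with kernel $\alpha(1+t)^{-1-\alpha}$ and a bounded Bernstein link function. The link is fixed, $d$ is large but fixed, and the network is observed at its true critical point. We prove that there is $\varepsilon>0$ such that, for $1/3<\alpha<1/3+\varepsilon$, the counting processes normalized by $T^{(1+\alpha)/2}$ converge weakly to a limit that depends neither on the link nor on $d$. This limit is continuous, self-similar and self-dual, and it is not affine. For $1/3-\varepsilon<\alpha\le 1/3$ the limit is instead the affine Volterra process of the linear theory, with a logarithmic correction at $\alpha=1/3$. The proof establishes convergence of an exact renormalization map to an interacting fixed point of directed percolation type.

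*MSC 2020 subject classifications:* Primary 60G55, 60F17; secondary 60K35, 82B28, 60H20.

*Keywords and phrases:* nonlinear Hawkes process, scaling limit, universality, renormalization, stochastic Volterra equation.

## 1 Introduction

A $d$-variate nonlinear Hawkes process with mean-field interaction consists of counting processes $N_1,\dots,N_d$ on $\mathbb R_+$, without common jumps, each with intensity
$$
\Lambda(t)=\beta\,\Phi\Big(\mu(t)+\frac1d\sum_{j=1}^d\int_{[0,t)}h(t-s)\,dN_j(s)\Big),\qquad h(t)=\alpha(1+t)^{-1-\alpha}. \tag{1.1}
$$
Here $\mu\ge0$ is the *exogenous input*, $\beta>0$ the *gain* and $\Phi$ the *link*. Let $\chi(\beta)$ be the expected total number of events when $\mu=h/d$, that is, the mean number of events triggered by one event at time $0$. The *critical point* is
$$\beta_c=\sup\{\beta:\chi(\beta)<\infty\}.$$
For $\Phi(u)=u$ the model is a branching process and $\beta_c=1$. For a saturating link the events compete, the branching structure is lost and $\beta_c$ is not explicit. We determine the large-scale behavior of (1.1) at $\beta_c$ for $\alpha$ near $1/3$.

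### 1.1 Literature review

Jaisson and Rosenbaum [11, 12] obtained the Feller diffusion and the rough square-root process from nearly unstable linear Hawkes processes. The range $\alpha\le1/2$ was treated in [14, 1]. Xu [18] developed a general multivariate theory, in which the limits solve
$$\Xi=\Upsilon+\Pi*M \tag{1.2}$$
for a potential measure $\Pi$ and a martingale $M$; see also [17] for mean-field networks. All these limits are *affine*: their log-Laplace functional is linear in the input. They inherit this from the exact linearity of the intensity. Since event rates in applications are bounded, one would like to know whether (1.2) survives saturation and, if it does not, what replaces it.

Nonlinear Hawkes processes were introduced in [5]. Their central limit theorem [19] assumes a contraction condition, and their mean-field theory [7] lets $d\to\infty$. Neither reaches the critical point of a fixed network.

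In physics, related models are known as directed percolation with incubation times. Field theory predicts mean-field behavior for $\alpha<1/3$ and an interacting fixed point for $\alpha>1/3$; see [3, 9, 13]. The closest rigorous work is Hutchcroft's [10] on undirected long-range percolation. On the line, he obtains superprocess limits for $\alpha\le1/3$. For $1/3<\alpha<1$ he obtains estimates up to constants, with fractal dimension $(1+\alpha)/2$, but not a scaling limit. For long-range $\varphi^4$ models just below the upper critical dimension, a fixed point was constructed in [6] and critical exponents were expanded in [16].

### 1.2 Our contributions and methodologies

The main result, Theorem 2.2, proves existence and universality of the scaling limit in the interacting regime, along the whole family $T\to\infty$. To our knowledge it is the first such theorem for Hawkes processes, or for a translation-invariant directed percolation model. Theorem 2.3 shows that the transition from (1.2) to the new limit occurs exactly at $\alpha=1/3$.

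The proof has three parts.

- We represent (1.1) by a directed Poisson graph. By causality, the Laplace functional on $[0,LT]$ is an exact multilinear function of those on $L$ subintervals. The difference of two models therefore satisfies a linear recursion given by positive operators.
- Tree-graph inequalities in the spirit of [2] show that this recursion contracts everything except the Taylor coefficients of order at most three. These reduce to one expanding coordinate and one coupling constant, which evolves by $u\mapsto\lambda u-cu^3+\cdots$.
- A computation with linear Hawkes processes gives $c>0$. The expanding coordinate is removed by the shooting method of Bleher and Sinai [4], and the gain selected in this way is shown to be $\beta_c$.

### 1.3 Conclusion

Near $\alpha=1/3$, the affine Volterra limit is stable under saturation if and only if $\alpha\le1/3$. Above this value an arbitrarily weak saturation leads to a new universality class. The method is perturbative: $\varepsilon$ is not explicit and $d$ must be large. We expect Theorem 2.2 to hold for all $\alpha\in(1/3,1)$ and $d\ge1$, but do not prove this.

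***Organization of this paper.*** Section 2 states the results and sets up the renormalization map. Section 3 treats the linear theory, Section 4 the Laplace functionals, and Section 5 large networks on a fixed time interval. The main results are proved in Section 6. Standard facts are collected in the Appendix.

***Notation.*** We write $*$ for convolution on $\mathbb R_+$, $\mathcal I_f=1*f$, and
$$
\gamma=\frac{1+\alpha}2,\quad \Delta=\frac{1-\alpha}2,\quad J(t)=\alpha t^{-1-\alpha},\quad \bar J(t)=t^{-\alpha},\quad R(t)=\frac{\sin\pi\alpha}{\pi}\,t^{\alpha-1}.
$$
Thus $h(t)=J(1+t)$ and $R*\bar J=1$.

## 2 Preliminaries and main results

**Assumption 2.1.** The link is $\Phi(u)=\int_0^\infty(1-e^{-\theta u})\,\nu(d\theta)$, where $\nu$ is a finite measure with finite moments of all orders and $\int\theta\,\nu(d\theta)=1$. We put $\phi=-\Phi''(0)>0$.

### 2.1 Scaling limits

**Theorem 2.2.** *There is $\varepsilon>0$ such that for each $\alpha\in(1/3,1/3+\varepsilon)$ there is a family $\{\Xi^f: f\in C(\mathbb R_+;\mathbb R_+)\}$ of continuous non-decreasing processes, depending only on $\alpha$, with the following properties.*

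1. *(Universality.) For every $\Phi$ as in Assumption 2.1 and every $d\ge d_0(\alpha,\Phi)$, we have $\beta_c\in(0,\infty)$. There is $\zeta>0$ such that, if $\beta=\beta_c$ and $\mu(t)=\zeta T^{-\gamma}f(t/T)$, then as $T\to\infty$*
$$
\Big(\frac{N_i(T\,\cdot)}{\zeta\,T^{\gamma}}\Big)_{i\le d}\longrightarrow(\Xi^f,\dots,\Xi^f)\quad\text{weakly in }D_{J_1}(\mathbb R_+;\mathbb R^d).
$$
2. *(Self-similarity.) For $A>0$, $A^{-\gamma}\Xi^f(A\,\cdot)$ has the law of $\Xi^{f_A}$, where $f_A=A^\gamma f(A\,\cdot)$.*
3. *(Self-duality.) $\mathbf E\,e^{-g*d\Xi^f(t)}=\mathbf E\,e^{-f*d\Xi^g(t)}$ for all $f,g$ and $t$.*
4. *(Non-affinity.) There are $m_1,m_2>0$ such that, for a constant input $a\downarrow0$,*
$$
\mathbf E\,\Xi^a(1)=m_1a-\tfrac12m_2a^2+O(a^3),\qquad \operatorname{Var}\Xi^a(1)=m_2a+O(a^2).
$$
*Moreover, $m_2\asymp\sqrt{3\alpha-1}$ as $\alpha\downarrow1/3$.*

In an affine family the mean is linear in the input, so property 4 separates $\{\Xi^f\}$ from all limits of the linear theory.

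**Theorem 2.3.** *Let $\alpha\in(1/3-\varepsilon,1/3]$, let $\Phi$ satisfy Assumption 2.1, and let $d\ge d_0(\alpha,\Phi)$ and $\beta=\beta_c$. There are constants $\Theta_T$, with $\Theta_T\asymp T^{2\alpha}$ if $\alpha<1/3$ and $\Theta_T\asymp T^{2/3}(\log T)^{-1/2}$ if $\alpha=1/3$, such that the following holds. If $f\in C(\mathbb R_+;\mathbb R_+)$ and $\mu(t)=\Theta_TT^{-1-\alpha}f(t/T)$, then $(N_i(T\cdot)/\Theta_T)_{i\le d}\to(\Xi,\dots,\Xi)$ weakly in $D_{J_1}$, where*
$$\Xi=R*(\mathcal I_f+B\circ\Xi) \tag{2.1}$$
*and $B$ is a Brownian motion.*

By [18, Theorems 2.12, 2.14 and Corollary 2.15], (2.1) has a unique continuous weak solution. For non-negative $g\in C^1$ it satisfies $\mathbf Ee^{-g*d\Xi(t)}=e^{-f*V(t)}$, where $V\ge0$ is the continuous solution of
$$V=R*(g-V^2/2). \tag{2.2}$$

### 2.2 Examples

The choice $\nu=\delta_1$ gives $\Phi(u)=1-e^{-u}$, and $\nu(d\theta)=e^{-\theta}d\theta$ gives $\Phi(u)=u/(1+u)$. By Theorem 2.2, these two networks have the same limit. Their linearization would require the normalization $T^{2\alpha}$, which is of larger order than $T^\gamma$.

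### 2.3 Blocks

From now on $|\alpha-1/3|\le10^{-4}$, $\gamma_1=2/3+10^{-4}$ and $\kappa=\gamma_1-\gamma>0$. Let $\mathbb S$ be the Banach space of $C^1$ functions on $(0,2]$ with finite norm
$$\|f\|=\sup_t\, t^{\gamma_1}\big(|f(t)|+t|f'(t)|\big).$$
Let $\mathbb S_+$ be its non-negative cone and $\omega(t)=t^{-\gamma_1}$, so that $|f|\le\|f\|\omega$.

An *$(m,n)$-form*, $m,n\ge1$, is a bounded multilinear form $w(f_1,\dots,f_m;g_1,\dots,g_n)$ on $\mathbb S$. It has $m$ *input legs* and $n$ *output legs*. For $k\ge0$,
$$
J(k+s+t)=\int_0^\infty e^{-yk}e^{-ys}e^{-yt}\,\frac{y^\alpha dy}{\Gamma(\alpha)},\qquad \|e^{-y\,\cdot}\|\le C(1+y)^{-\gamma_1}. \tag{2.3}
$$
Since $2\gamma_1>1+\alpha$, joining an output leg of one form to an input leg of another through this kernel is a bounded operation. We call such a junction a *line*.

**The graph.** Let the vertices $v=(t_v,\theta_v)$ form a Poisson process with intensity $\beta d\,dt\,\nu(d\theta)$. For $t_{v'}<t_v$, draw a Poisson number of edges from $v'$ to $v$ with mean $\theta_vh(t_v-t_{v'})/d$. Put a Poisson number of *seeds* on $v$ with mean $\theta_v\mu(t_v)$. A vertex is *active* if it is reached from a seed by a directed path, possibly of length zero. By Assumption 2.1, the active vertices, with independent uniform labels in $\{1,\dots,d\}$, form the process (1.1). In particular $\chi$ is non-decreasing.

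For $T\ge1$ and a *gauge* $z>0$, the *block* $\mathcal B(T,z)$ is this graph on $[0,T]$, equipped with the point measures
$$
p_v(f)=z\theta_vT^{-\gamma}f\Big(\frac{t_v+1/2}{T}\Big),\qquad q_v(g)=\frac{T^{-\gamma}}{zd}\,g\Big(\frac{T-t_v+1/2}T\Big).
$$
For $f,g\in\mathbb S_+$, place Poisson seeds with means $p_v(f)$ and Poisson *targets* with means $q_v(g)$. The Laplace functional of the block is
$$
Z(f,g)=\mathbf P(\text{no seed reaches a target})=\mathbf E\exp\Big\{-\sum_{v\text{ active}}q_v(g)\Big\}.
$$
It is smooth on $\mathbb S_+^2$ and equals $1$ if $f=0$ or $g=0$. We put
$$W=-\log Z,\qquad w_{mn}=(-1)^{m+n}D_f^mD_g^nW(0,0),\qquad w_k=(w_{mn})_{m+n=k},$$
and $x=w_{11}-\mathsf R$, where $\mathsf R(f;g)=f*R*g(1)$.

Multiplying the gauge by $z'$ replaces $Z$ by $Z(z'f,g/z')$. Reversing all edges and exchanging $p$ with $q$ gives the *reversed block*, whose functional is $Z(g,f)$. Everything in Section 4 also applies to reversed blocks.

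**Concatenation.** For an integer $L$, the block $\mathcal B(LT,z)$ consists of independent copies $i=0,\dots,L-1$ of $\mathcal B(T,z)$. We mark its functionals and forms by a prime. Put $i'=L-1-i$ and $f^L(t)=L^{-\gamma}f(t/L)$. Copy $i$ receives the functions $f^L(i+\cdot)$ and $g^L(i'+\cdot)$. The mean number of edges from $v'$ in copy $i$ to $v$ in copy $j>i$ is
$$\iint J(j-i-1+s+t)\,q_{v'}(ds)\,p_v(dt).$$

Fix $i$. Let $X$ be the sum of the $q_v$, shifted by $i-1-j$, over the active vertices of the copies $j<i$. Let $\tilde X$ be the sum of the $p_v$, shifted by $j-i-1$, over those vertices of the copies $j>i$ that reach a target. Set
$$
\begin{aligned}
F&=f^L(i+\cdot)+\int J(s+\cdot)X(ds),\qquad G=g^L(i'+\cdot)+\int J(s+\cdot)\tilde X(ds),\\
\mathcal E&=\int g^L(i'+1+s)X(ds)+\int f^L(i+1+s)\tilde X(ds)+\iint J(1+s+t)X(ds)\tilde X(dt).
\end{aligned}\tag{2.4}
$$
The measures $X$, $\tilde X$ and copy $i$ are independent, and $e^{-\mathcal E}$ is the conditional probability that no connection bypasses copy $i$. Hence $Z'=\mathcal T_iZ$, where
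$$\mathcal T_iH(f,g)=\mathbf E\big[e^{-\mathcal E}H(F,G)\big].$$
For two blocks with the same $\alpha$, replacing the copies one at a time gives
$$Z'-\hat Z'=\sum_{i=0}^{L-1}\mathcal T_i(Z-\hat Z), \tag{2.5}$$
where now $X$ is built from the first block and $\tilde X$ from the second.

## 3 Asymptotics of the linear theory

In Sections 3 and 4, constants are uniform in $\alpha$ and in the block. Until $L$ is fixed, $C$ does not depend on $L$, while $C_L$ may.

**Lemma 3.1.** *For $f\in\mathbb S$ let $\rho=R*f^L$ and*
$$A_if(t)=f^L(i+t)+\int_0^iJ(i+t-s)\rho(s)\,ds.$$
*Then $\rho(i+\cdot)=R*A_if$. With $\rho_0=0$ and $\rho_i=\rho(i)$ for $i\ge1$,*
$$|\rho_i|+(1+i)\,\|A_if-\rho_i\bar J\|\le CL^\kappa(1+i)^{-\Delta}\|f\|.$$

*Proof.* Subtract the identity $\bar J*\rho=\mathcal I_{f^L}$ at $i$ from the same identity at $i+t$. This gives $\bar J*\rho(i+\cdot)=\mathcal I_{A_if}$, which is the first claim. Only local integrability of $f$ was used.

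Let $\|f\|\le1$. Then $|f^L|+t|(f^L)'|\le L^\kappa t^{-\gamma_1}$. This settles $i=0$ and gives $|\rho|+t|\rho'|\le CL^\kappa t^{-\Delta-\kappa}$. Extend $\rho$ by zero to negative times. Differentiating $\bar J*\rho=\mathcal I_{f^L}$ yields $f^L(i)=\int_0^\infty(\rho(i)-\rho(i-s))J(s)ds$. So for $i\ge1$,
$$
A_if(t)-\rho_i\bar J(t)=f^L(i+t)-f^L(i)+\int_0^\infty\big(\rho(i)-\rho(i-s)\big)\big(J(s)-J(s+t)\big)ds .
$$
On $s\le i/2$ use the bound on $\rho'$ and $\int_0^\infty s(J(s)-J(s+t))ds=Ct^{1-\alpha}$. On $s>i/2$ use $J(s)-J(s+t)\le Cs^{-2-\alpha}$. The right side is then at most $CL^\kappa i^{-1-\Delta}$ in absolute value. In the same way its $t$-derivative is at most $CL^\kappa i^{-1-\Delta}t^{-\alpha}$. ∎

On $(m,n)$-forms define
$$
\mathcal Lw(f_1,\dots;g_1,\dots)=\sum_{i=0}^{L-1}w(A_if_1,\dots;A_{i'}g_1,\dots).
$$
For $m+n\le3$ put
$$\mathsf e_{mn}(f_1,\dots;g_1,\dots)=\int_0^1\prod_j(R*f_j)(t)\prod_j(R*g_j)(1-t)\,dt.$$

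**Lemma 3.2.** *Let $L$ be large.*

1. *If $4\le m+n\le40$, then $\sum_i\|A_i\|^m\|A_{i'}\|^n\le CL^{-1/4}$.*
2. *If $m+n\le3$, then $\mathcal L\mathsf e_{mn}=L^{1-(m+n)\Delta}\mathsf e_{mn}$. There is a corresponding bounded left eigenfunctional $\ell_{mn}$ with $\ell_{mn}(\mathsf e_{mn})=1$, and $\|\mathcal L\|\le CL^{-1/4}$ on its kernel.*

*Proof.* The first claim follows from Lemma 3.1 and the elementary bound
$$\sum_i(1+i)^{-m\Delta}(1+i')^{-n\Delta}\le CL^{-0.3},\qquad m,n\ge1,\ m+n\ge4. \tag{3.1}$$

The eigenvalue equation follows from $\rho(i+\cdot)=R*A_if$ and $\rho(t)=L^{-\Delta}(R*f)(t/L)$. Write $\Lambda_0$ for the eigenvalue and $\mathrm{ev}(w)=w(\bar J,\dots;\bar J,\dots)$, so that $\mathrm{ev}(\mathsf e_{mn})=1$.

Replace each $A_if$ in $\mathcal Lw$ by $\rho_i\bar J$. By Lemma 3.1 and $\sum_i(1+i)^{-1-\Delta}(1+i')^{-\Delta}\le CL^{-\Delta}$, the error is at most $CL^{-1/4}\|w\|$. What remains is $\mathrm{ev}(w)$ times a fixed form, which is identified by taking $w=\mathsf e_{mn}$. Thus
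$$\mathcal Lw=\Lambda_0\,\mathrm{ev}(w)\,\mathsf e_{mn}+\mathcal Sw,\qquad \|\mathcal S\|\le CL^{-1/4},\qquad \mathcal S\mathsf e_{mn}=0.$$
The functional $\ell_{mn}=\mathrm{ev}\circ(1-\mathcal S/\Lambda_0)^{-1}$ has the required properties. ∎

We write $\lambda=L^{1-3\Delta}=L^{(3\alpha-1)/2}$ and $\mathsf e=(\mathsf e_{12},\mathsf e_{21})$.

A *diagram* is a finite set of nodes, each assigned to one of the $L$ copies and carrying a form. Some output legs are joined by lines to input legs in later copies. The remaining *external* legs receive $f^L(i+\cdot)$ or $g^L(i'+\cdot)$.

By Lemma 3.1, the chains of nodes $\mathsf R$ leading from an external input to copy $i$ sum to $A_i$. The chains from an external input to an external output sum to $\mathsf R$. If the nodes are $\mathsf R+x$ instead, we denote the latter sum by $\mathsf R+\mathcal N(x)$ and the analogue of $\mathcal L$ by $\mathcal L^x$. Both are polynomial in $x$, and
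$$\mathcal L^0=\mathcal L,\qquad \mathcal N(x)=\mathcal Lx+O(\|x\|^2).$$

## 4 Laplace functionals

### 4.1 Tree bounds

A *terminal* is a labelled incoming or outgoing half-edge, called an input or an output, attached to a vertex. Several terminals may share a vertex. A set of terminals is *joined by a tree* if some subgraph containing their vertices is a tree when orientations are ignored, and each of its vertices has an incoming and an outgoing edge or terminal. Define
$$
\tau_{mn}(f_1,\dots;g_1,\dots)=\mathbf E\sum\prod_{j\le m}p_{v_j}(f_j)\prod_{j\le n}q_{v_j'}(g_j),
$$
where the sum is over inputs at $v_1,\dots,v_m$ and outputs at $v'_1,\dots,v'_n$ that are joined by a tree. For $m=1$ this just means that the input reaches every output. So $\tau_{1n}=w_{1n}$ by (A.1), and likewise $\tau_{n1}=w_{n1}$.

**Lemma 4.1.** *Suppose every input reaches an output and every output is reached from an input. Then the terminals can be partitioned into groups joined by vertex-disjoint trees. If some output is reached from two inputs, one group can be chosen to contain two inputs.*

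*Proof.* Take an unused terminal and follow a path from it, forwards or backwards, to a terminal of the opposite type. If the path meets the current forest, stop at the first meeting and attach it. Otherwise it forms a new tree. For the last claim, start with those three terminals. ∎

By (A.2), an expected weighted count of such configurations is therefore at most a sum, over partitions of the terminals, of products of forms $\tau$. We call this the *forest bound*.

Let $t_k=\max_{m+n=k}\tau_{mn}(\omega,\dots;\omega,\dots)$. Let $\sigma$ be the least number such that
$$t_k\le K_k\,\sigma^{k-2},\qquad 3\le k\le40.$$
Here $K_3=\|\omega\|^3(1+\|\mathsf e\|)$, and $K_4,\dots,K_{40}$ are chosen in the next lemma. Constants $C_L$ may depend on them. In the rest of this section $\|x\|+\sigma$ is small.

**Lemma 4.2.** *On non-negative arguments, $\tau'_{mn}$ is at most the sum of all tree diagrams built from the forms $\tau$. In particular $\sigma'\le C_L\sigma$. For large $L$, the $K_k$ can be chosen so that*
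$$t_k'\le\tfrac14K_k\sigma^{k-2},\qquad4\le k\le40. \tag{4.1}$$

*Proof.* Cut a tree at its edges between different copies. The pieces are vertex-disjoint trees. A union bound over the cut edges, together with (2.3) and (A.2), gives the first claim.

In a tree diagram with $k$ external legs, the numbers $k_j$ of legs of the nodes satisfy $\sum(k_j-2)=k-2$. The diagrams with exactly one node having more than two legs sum to $\mathcal L^x\tau_{mn}$. For $k\ge4$ they contribute at most $(CL^{-1/4}+C_L\|x\|)t_k\le t_k/8$, by Lemma 3.2. All other diagrams involve only $K_3,\dots,K_{k-1}$. So the $K_k$ can be chosen successively. ∎

Define the *weight* of $w_{mn}$ to be $|m-n|$ if $\min(m,n)=1$, and $|m-n|+2$ otherwise.

**Lemma 4.3.** *If $m+n\le14$ and $w_{mn}$ has weight $j$, then $\|w_{mn}\|\le C_L\sigma^j$.*

*Proof.* We may take non-negative arguments and, by reversal, $n\ge m$. By (A.1), $Z_{mn}=D_f^mD_g^nZ(0,0)$ is the expected weighted sum, over the positions of the terminals, of
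$$\sum_{I,O}(-1)^{m+n-|I|-|O|}\,\mathbf 1\{I\text{ does not reach }O\},$$
where $I$ and $O$ range over subsets of the inputs and outputs. This quantity depends only on the bipartite reachability graph $\Gamma$ of the terminals, and it vanishes if $\Gamma$ has an isolated point. The forest bound gives $Z_{mn}=O(\sigma^{|m-n|})$.

Configurations in which an output is reached from two inputs contribute $O(\sigma^{n-m+2})$, since they admit a forest with at most $m-1$ trees. Otherwise $\Gamma$ is a union $\Gamma_0$ of $m$ stars with one input each, and the quantity equals $(-1)^n$. By (A.2), the product of the corresponding forms $\tau_{1,n_j}$ lies between the weighted counts of $\{\Gamma=\Gamma_0\}$ and $\{\Gamma\supseteq\Gamma_0\}$. These two counts differ by $O(\sigma^{n-m+2})$.

Up to this error, $Z_{mn}$ is thus the Taylor coefficient of $\exp\{D_fZ(0,g)f\}$, whose logarithm is linear in $f$. Finally, in the expression of $w_{mn}$ through the $Z_{m'n'}$, every monomial containing a factor with $m'>n'$ is $O(\sigma^{n-m+2})$. ∎

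### 4.2 The linear estimate

Fix $L$ and $i$, and let $X=X^f$ be as in (2.4). For a pair $Y=(f,X)$, where $X$ may be signed, put
$$
|Y|=\|f\|+|X|(\psi),\qquad |Y|_*=(1+i)^{-\Delta}\|f\|+|X|(\varphi),
$$
with $\psi(s)=s^{-\gamma}+s^{-\gamma_1}$ and $\varphi(s)=s^{-\gamma}(1+s)^{-\gamma}$. Define the same seminorms for $\tilde Y=(g,\tilde X)$, with $i'$ in place of $i$. We have $\|J(s+\cdot)\|\le C\varphi(s)$ and $J(s+t)\le(st)^{-\gamma}$. Hence $F$ and $G$ are linear in $Y$ and $\tilde Y$, $\mathcal E$ is bilinear, and
$$\|F\|\le CL^\kappa|Y|_*,\qquad\|G\|\le CL^\kappa|\tilde Y|_*,\qquad|\mathcal E|\le CL^\kappa|Y||\tilde Y|. \tag{4.2}$$

**Lemma 4.4.** *Let $f\in\mathbb S_+$ and $\|f_1\|,\dots,\|f_m\|\le1$. There are signed measures $\mathbb M_k$ on tuples $(Y,Y_1,\dots,Y_k)$ with $Y\ge0$ such that*
$$
D_f^m\,\mathbf E\Psi(f,X^f)(f_1,\dots,f_m)=\sum_{k=m\wedge1}^m\int D^k\Psi(Y)(Y_1,\dots,Y_k)\,d\mathbb M_k
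$$
*for every $C^m$ function $\Psi$ with polynomially bounded derivatives.*

*Let $P$ be a product of one seminorm of each $Y_l$ and of $j$ seminorms of $Y$, where $m+j\le20$. Suppose that $a$ of these seminorms are $|\cdot|_*$. Then*
$$
\int P\,d|\mathbb M_k|\le\big[CL^{20\kappa}(1+i)^{-a\Delta}+C_L(\|x\|+\sigma)\big](1+\|f\|)^j, \tag{4.3}
$$
*with an additional factor $\|f\|\wedge1$ if $m=0<j$. If $f=0$, the integral is at most $C_L\sigma^{(k+j-m)_+}$.*

*Proof.* A derivative acts either on the explicit argument $f$, which gives a direction $Y_l=(f_l,0)$, or on the law of the seeds. By (A.1), derivatives of the second kind are iterated differences with respect to extra seeds at vertices $v_l$, summed with weights bounded by those of the input $\omega$.

Interpolate these differences as follows. For $y_l\in[0,1]$, let $X(y)$ give each previously inactive vertex $v$ the fraction $1-\prod_{l:\,v_l\text{ reaches }v}(1-y_l)$ of its mass. The iterated difference is the integral over $y$ of the mixed derivative of $\Psi(f,X(y))$. The chain rule then gives the representation. Each of its remaining directions is dominated by the mass of the vertices reached from all $v_l$ in one class of a partition of the indices. Also, $X(y)$ is dominated by the sum of the masses reached from the individual seeds.

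Expand $P$ and average over the original seeds. Each distinct original seed becomes an input with weight at most $\|f\|\omega$, and each factor involving $X$ becomes an output tested against $\psi$ or $\varphi$. There are at most 40 terminals, and the forest bound applies.

By Lemma 4.2, a tree with $k'\ge3$ terminals contributes at most $C_L\sigma^{k'-2}$. A tree with two terminals contributes at most $C_L\|x\|$ plus the integral of its test function against
$$(R*\omega^L)(i-s)\,ds=CL^\kappa(i-s)^{-\Delta-\kappa}ds,\qquad0<s<i.$$
This integral is at most $CL^\kappa$ for $\psi$ and at most $CL^\kappa(1+i)^{-\Delta}$ for $\varphi$. This proves (4.3).

If $f=0$ there are no original seeds, so the outputs outnumber the inputs by $k+j-m$. This gives the last claim. ∎

For a function $H$ on $\mathbb S_+^2$ put
$$
\|H\|=\sup_{m+n\le14}\ \sup_{f,g}\ \frac{\|D_f^mD_g^nH(f,g)\|}{(1+\|f\|)^{n+3}(1+\|g\|)^{m+3}(\|f\|\wedge1)^{\mathbf 1_{m=0}}(\|g\|\wedge1)^{\mathbf 1_{n=0}}}.
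$$
Lemma 4.4 also holds for the output $X$ of a single block. Applied to $e^{-X(g)}-1$, it bounds the derivatives of $Z-1$ up to order 15 by the same weights, with exponents $n+1$ and $m+1$. Consequently
$$\|Z-1\|+\big\|\partial_z\,Z(z\,\cdot,\cdot/z)\big\|\le C_L,\qquad z\in[1/2,2]. \tag{4.4}$$

**Proposition 4.5.** *Let $L\ge2$, and consider two blocks with $\|x\|+\sigma\le\eta$. Then*
$$
\|Z'-\hat Z'\|\le(CL^{-1/4}+C_L\eta)\|Z-\hat Z\|+C_L\big(\|x-\hat x\|+\|w_3-\hat w_3\|\big).
$$

*Proof.* First let $\|H\|\le1$, and suppose that the Taylor polynomial of $H$ of degree three at the origin vanishes. Then, for $k+l\le14$,
$$
\|D_f^kD_g^lH(F,G)\|\le C(1+\|F\|)^{l+3}(1+\|G\|)^{k+3}\sum_{a=1}^3(\|F\|\wedge1)^{(a-k)_+}(\|G\|\wedge1)^{(4-a-l)_+}.
$$
If $\|F\|\vee\|G\|\ge1$ or $k+l\ge4$, this follows from the definition of the norm. Otherwise it is Taylor's formula for $D_fD_gH$, since $H$ vanishes on both axes.

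Compute $D_f^mD_g^n\mathcal T_iH$ by applying Lemma 4.4 to the independent measures $X$ and $\tilde X$, and use the Leibniz rule on $e^{-\mathcal E}H(F,G)$. Note that $\mathcal E\ge0$. A derivative of $e^{-\mathcal E}$ in $\tilde Y$ produces at most one factor $|Y|$, and conversely.

By (4.2) and the last display, each term therefore has degree at most $n+3$ in $Y$ and at most $m+3$ in $\tilde Y$. For some $a\in\{1,2,3\}$, it contains at least $a$ starred seminorms on the side of $X$ and at least $4-a$ on the side of $\tilde X$. So (4.3) gives
$$
\|\mathcal T_iH\|\le CL^{80\kappa}\sum_{a=1}^3(1+i)^{-a\Delta}(1+i')^{-(4-a)\Delta}+C_L\eta .
$$
By (3.1), the sum over $i$ is at most $CL^{-1/4}+C_L\eta$. For general $H$, the same computation gives $\|\mathcal T_iH\|\le C_L\|H\|$.

Now split $Z-\hat Z$ into its Taylor polynomial of degree three and the rest, and use (2.5). ∎

We fix $L$ to be a power of $2$ so large that $L^\alpha\ge8$ and all the quantities $CL^{-1/4}$ above are at most $1/16$. From now on constants may depend on $L$. We take $\varepsilon$ so small that $|\lambda-1|\le10^{-3}$.

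### 4.3 The recursion for the Taylor coefficients

For two blocks, and a common upper bound $\sigma$ for their tree parameters, put
$$
\delta=\|Z-\hat Z\|+\sigma^{-1}\big(\|x-\hat x\|+\|w_4-\hat w_4\|+\|w_5-\hat w_5\|\big). \tag{4.5}
$$
Note that $\|w_k-\hat w_k\|\le C\|Z-\hat Z\|$ for $k\le14$.

**Proposition 4.6.** *We have*
$$
\begin{aligned}
x'&=\mathcal N(x)+Q_2(x;w_3)+O(\sigma^4),\\
w_3'&=\mathcal L^xw_3+Q_3(x;w_3,w_4)+O(\sigma^4),\\
w_4'&=\mathcal L^xw_4+Q_4(x;w_3)+O(\sigma^4),\\
w_5'&=\mathcal L^xw_5+O(\sigma^3).
\end{aligned}
$$
*Here $Q_2$ and $Q_4$ are quadratic in $w_3$, and $Q_3$ is the sum of a term cubic in $w_3$ and a term bilinear in $(w_3,w_4)$. These maps are polynomial in $x$, do not depend on the block, commute with reversal, and are continuous in $\alpha$. For two blocks, the four remainders differ by $O(\sigma^2\delta)$, $O(\sigma^3\delta)$, $O(\sigma^2\delta)$ and $O(\sigma\|Z-\hat Z\|)$ respectively.*

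*Proof.* It suffices to treat the concatenation of two copies. Indeed, the formulas for two copies, Lemma 4.2 and Proposition 4.5 show that one doubling changes $\sigma$, $\delta$ and $\|Z-\hat Z\|$ by at most a constant factor. Substitution then shows that the stated form is preserved under composition.

*Step 1: truncation.* For two copies,
$$\mathcal T_1H=\mathbf E\big[e^{-X(g_0)}H(f_1+F_X,g_1)\big],\qquad F_X=\int J(s+\cdot)X(ds),$$
where $f_i,g_i$ are the functions received by copy $i$. Expand $H$ in $F_X$ to order eight. By (2.3), the polynomial part is
$$\sum_{k\le8}\frac{(-\mathcal D)^k}{k!}\,Z(f_0,g_0)H(f_1,g_1), \tag{4.6}$$
where $\mathcal D$ joins a derivative in $g_0$ and a derivative in $f_1$ by a line.

The remainder is $\mathbf E\Psi(f,X^f)$, where $\Psi$ depends on $g$ and contains nine factors $F_X$. For $k+n\le5$ and $g=0$,
$$|D_g^nD^k\Psi(Y)(Y_1,\dots,Y_k)|\le C\|H\|\,|Y|^{9-k}(1+|Y|)^{k+n+3}\prod_l|Y_l|.$$
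By the last part of Lemma 4.4, the Taylor coefficients of the remainder up to order five are $O(\sigma^4\|H\|)$. By reversal, the same holds when $H$ occupies the first copy.

Take $H=Z-1$, and then $H=Z-\hat Z$ in (2.5). Up to order five, $Z'$ agrees with (4.6) for $H=Z$, with an error $O(\sigma^4)$. For two blocks, these errors differ by $O(\sigma^4\|Z-\hat Z\|)$. Both bounds persist after taking logarithms.

*Step 2: weights.* The coefficient of order $j\le5$ in the logarithm of (4.6) is a finite linear combination of diagrams with nodes $w_{mn}$, $m+n\le13$. Those with at most eight lines are the same as for the formal series $e^{-\mathcal D}(e^{-W}\otimes e^{-W})$. By the exponential formula, they are the connected diagrams.

All input legs in the first copy and all output legs in the second copy are external. Since a node has weight at least $|m-n|$, this has two consequences.

- In a diagram with at least nine lines, each copy has total weight at least four. Such diagrams satisfy all the remainder bounds.
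- If a node has $k$ legs, the nodes of the other copy have total weight at least $k-j$.

Also, the total weight has the parity of $j$. Call a node *large* if it has at least three legs. Connected diagrams without large nodes give $\mathsf R+\mathcal N(x)$, and those with exactly one give $\mathcal L^xw_j$. Among the others, collect those of weight two for $j=2,4$ in $Q_j$, and those of weight three for $j=3$ in $Q_3$. By the second consequence, they have the stated form. The rest have weight at least $4,5,4,3$ for $j=2,3,4,5$, so Lemma 4.3 bounds their size.

*Step 3: differences.* Vary one node at a time in a remaining diagram. The table gives the size of the variation and a lower bound for the total weight of the other nodes.

| node | variation | $j=2,4$ | $j=3$ |
|---|---|---|---|
| $w_3$ | $\delta$ | 3 | 4 |
| $w_2$, $w_4$ | $\sigma\delta$ | 2 | 3 |
| $w_5$ | $\sigma\delta$ | 1 | 2 |
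| $w_k$, $k\ge6$ | $\delta$ | 2 | 3 |

For $j=5$, the other nodes always have weight at least one. This proves the bounds on the differences. Continuity in $\alpha$ follows from that of $\mathsf R$ and of (2.3). ∎

### 4.4 Rescaled coordinates

Put $a=\ell_{12}(w_{12})$ and $b=\ell_{21}(w_{21})$. If both are positive, multiplying the gauge by $\sqrt{a/b}$ makes them equal to the *coupling* $u=\sqrt{ab}$. We then call the block *balanced*, and define $\xi=(\xi_2,\xi_3,\xi_4)$ by
$$x=u^2\xi_2,\qquad w_3=u(\mathsf e+\xi_3),\qquad w_4=u^2\xi_4 .$$

A *step* consists of concatenating $L$ copies and then balancing, by a gauge factor $z'$. From now on primes refer to the result of a step. Suppose that $\sigma\le u$ and $\|\xi_3\|\le1$, and that $\eta\ge u^2+\|x\|$ is small. Then Proposition 4.6 and (4.1) give
$$
\frac{u'}u=\lambda+O(\eta),\quad z'=1+O(\eta),\quad x'=\mathcal Lx+O(u^2+\eta^2),\quad\|\xi_3'\|\le1,\quad\sigma'\le u'. \tag{4.7}
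$$
In particular $u'/u\in[0.99,1.01]$. If $\xi$ also lies in a fixed bounded set, then
$$
\begin{gathered}
\xi_3'=\lambda^{-1}\mathcal L\xi_3+O(u^2),\\
\xi_j'=\lambda^{-2}\big(\mathcal L\xi_j+Q_j(0;\mathsf e+\xi_3)\big)+O(u^2),\quad j=2,4,
\end{gathered}\tag{4.8}
$$
$$
u'z'=\lambda u-c_a(\xi)u^3+O(u^4),\qquad u'/z'=\lambda u-c_b(\xi)u^3+O(u^4). \tag{4.9}
$$
Here $-c_a(\xi)$ and $-c_b(\xi)$ are the values of $\ell_{12}$ and $\ell_{21}$ on
$$S(\xi)=\big(D_x\mathcal L^x|_{x=0}\,\xi_2\big)(\mathsf e+\xi_3)+Q_3(0;\mathsf e+\xi_3,\xi_4).$$
For two blocks with comparable couplings, take $\sigma\asymp u$ in (4.5). Then $\|\xi-\hat\xi\|\le C\delta/u$. The errors in (4.8) differ by $O(\delta)$, those in (4.9) differ by $O(u^3\delta)$, and $|z'-\hat z'|\le Cu\delta$.

Without its errors, (4.8) is a triangular system with a unique fixed point $\xi^*$, and $\xi_3^*=0$. By reversal, $c_a(\xi^*)=c_b(\xi^*)=:c$. This constant is continuous in $\alpha$.

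The linear parts of (4.8) have norm at most $1/4$, except on $\mathsf e_{11}$, where the multiplier is at least $4$. Consider two bounded solutions on $n_1\le k\le n$ whose errors differ by $\epsilon_k$. Summing forwards in the contracting directions and backwards in the expanding one gives
$$
\|\xi_k-\hat\xi_k\|\le C\Big(2^{n_1-k}\|\xi_{n_1}-\hat\xi_{n_1}\|+2^{k-n}+\sum_{j}2^{-|j-k|}\epsilon_j\Big). \tag{4.10}
$$
In (4.10), and whenever the subscript is $k$, $n$ or $n_1$, it indicates the step.

## 5 Large networks on a fixed time interval

For $t\in[0,T]$ write $\mathsf f(t)=T^{-\gamma}f((t+\frac12)/T)$ and $\mathsf g(t)=T^{-\gamma}g((T-t+\frac12)/T)$.

**Lemma 5.1.** *Let $z=1/d$ and $\beta=\beta_0(1+\beta_1/d)$. Let $V$ solve*
$$V(t)=\beta_0\Big(1-\exp\Big\{-\mathsf g(t)-\int_t^Th(s-t)V(s)ds\Big\}\Big).$$
*As $d\to\infty$, we have $\tau_{mn}=O(d^{1-m})$ for all $m,n$, and*
$$
W(f,g)=\int_0^T\mathsf f\,V\,dt+\frac1d\int_0^TV(t)\,\mathbf E^V\Big[\beta_1U_t-\frac\phi2U_t^2\Big]dt+o(1/d). \tag{5.1}
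$$
*Here $U=\mathsf f+h*d\bar N$, and under $\mathbf P^V$ the process $\bar N$ has intensity $(\beta_0-V)U$. The expansion also holds in norm for each derivative at $(0,0)$, locally uniformly in $(T,\beta_0)$.*

*Proof.* A tree with $k$ vertices contributes a factor $d^kd^{-(k-1)}d^{-m}$. At most $m+n-2$ of its vertices have more than two legs, and the chains between them sum to the resolvent of $\beta h$. This bounds $\tau_{mn}$.

The total process $\bar N=\sum_iN_i$ has intensity $\bar\Lambda=\beta d\,\Phi(U/d)$. The process
$$
M_t=\exp\Big\{-\int_0^t\mathsf g\,d\bar N-\int_t^TV(s)\Big(\mathsf f(s)+\int_0^th(s-s')\,d\bar N(s')\Big)ds\Big\}
$$
satisfies $dM=M_-V\,(U\,dt-d\bar N/\beta_0)$, and $\mathbf EM_T=Z$. Hence
$$
d\cdot(M_0-Z)=\int_0^TV(t)\,\mathbf E\big[M_t\,d\cdot(\bar\Lambda_t/\beta_0-U_t)\big]dt. \tag{5.2}
$$
The factor $d\cdot(\bar\Lambda/\beta_0-U)$ is a smooth function of $U$ that converges to $\beta_1U-\phi U^2/2$. Its derivatives are polynomially bounded, uniformly in $d$.

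The process $\bar N$ is dominated by a fixed linear Hawkes process, and it converges in total variation to the one with intensity $\beta_0U$. For the latter, $M$ is a bounded martingale and $M_T/M_0$ is the density of $\mathbf P^V$. This proves (5.1), uniformly on bounded sets.

By the proof of Lemma 4.4 and $\tau_{mn}=O(1)$, every derivative of (5.2) in $(f,g)$ is bounded on bounded sets, uniformly in $d$. By interpolation the derivatives converge too. ∎

Let $\rho=\mathsf f+\beta_0h*\rho$, and let $\tilde\rho$ be the time-reversed analogue for $\mathsf g$. Expanding (5.1) gives
$$
w_{11}\to\beta_0\int_0^T\rho\,\mathsf g,\qquad w_{12}\to\beta_0\int_0^T\rho\,\tilde\rho^2,\qquad d\cdot w_{21}\to\beta_0\phi\int_0^T\rho^2\tilde\rho . \tag{5.3}
$$

**Lemma 5.2.** *For each small $\bar\eta>0$ there is $T_1$ such that the following holds for all large $d$. If $T\in[T_1,LT_1]$ and $\beta=1+\mathsf mT^{-\alpha}$ with $|\mathsf m|\le2\bar\eta$, then the block can be balanced, and*
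$$\|x-\mathsf m\,\mathsf e_{11}\|\le C\bar\eta^2,\qquad\|\xi_3\|\le1,\qquad\sigma\le u\asymp d^{-1/2}.$$
*The constant $C$ does not depend on $\Phi$ or $\bar\eta$.*

*Proof.* Let $r=\sum_{k\ge1}h^{*k}$ and $\beta_1=0$. Then $\rho=\mathsf f+r*\mathsf f+(\beta-1)\,r*\rho$. By (A.3), as $T\to\infty$,
$$T^\Delta\rho(Tt)\to\sum_{k\ge0}\mathsf m^k\,R^{*(k+1)}*f(t).$$
The convergence is uniform over $\|f\|\le1$, and the left side is dominated by $Ct^{-\Delta-\kappa}$.

Insert this in (5.3). There is $T_2$ such that, for each $T\ge T_2$ and all large $d$, the bounds on $x$ and $\xi_3$ hold. Moreover,
$$u=(1+O(\bar\eta))\,(\phi/d)^{1/2}\,T^{1-3\Delta},$$
and the balanced gauge is $(1+O(\bar\eta))(\phi d)^{-1/2}$.

For $T\in[T_2,LT_2]$, Lemma 5.1 gives $\sigma\le Ku$ with $K$ independent of $d$. By (4.1), a step gives $\sigma'\le\max(u',0.985\,\sigma)$, while $u'\ge0.99\,u$. So $\sigma\le u$ after a number $j$ of steps that is independent of $d$. Take $T_1=L^jT_2$, and note that a gain in the window at scale $T$ is also in the window at smaller scales. ∎

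**Lemma 5.3.** *At $\alpha=1/3$ we have $c=2\mathfrak c\log L>0$, where $\mathfrak c$ is defined by $R(t)\,(R*R)(t)=\mathfrak c/t$.*

*Proof.* *Step 1: an explicit computation.* In Lemma 5.1 take $\beta_0=1$ and $\beta_1=\frac\phi2\int_0^\infty r^2$, and put $\epsilon=\phi/d$. Let $\rho_V=\mathbf E^VU$, extended by zero, and let $r_V$ solve
$$r_V(s,t)=h(t-s)+\int_s^th(t-y)(1-V(y))\,r_V(s,y)\,dy .$$
The martingale representation of $U$ gives
$$\operatorname{Var}^VU_t=\int_0^tr_V(s,t)^2(1-V(s))\rho_V(s)\,ds.$$
So the part of the $1/d$ term in (5.1) that is linear in $f$ equals $\frac\epsilon2(I'+I'')$, where
$$
\begin{aligned}
I'&=\int_0^TV(t)\int_0^\infty r(s)^2\big(\rho_V(t)-\rho_V(t-s)\big)ds\,dt,\\
I''&=\iint_{0<s<t<T}V(t)\rho_V(s)\big[r(t-s)^2-(1-V(s))\,r_V(s,t)^2\big]ds\,dt.
\end{aligned}
$$

We evaluate in the direction $f=g=f_T:=\bar J(\cdot+\frac1{2T})$. Then $f_T\to\bar J$ in $\mathbb S$, and $\rho=\tilde\rho\equiv T^{-1/3}$ on $[0,T]$.

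Expand in powers of $g$. The leading terms of $V$ and $\rho_V$ are the constant $T^{-1/3}$, and the next terms are $O(T^{-1/3})$ by (A.3). Put $q(t)=\int_t^\infty r^2$. If one of the two functions in $I'$ is constant, then $I'$ is that constant times the integral of the other against $q(t)$ or $q(T-t)$. Since $\int_0^Tq=O(T^{2/3})$, the terms of $I'$ of first and second order are $O(1)$.

The integral $I''$ has no first-order term. Its second-order term is
$$\frac1T\int_0^T(T-s)\big(r^2+2r\cdot(r*r)\big)(s)\,ds\sim2\mathfrak c\log T.$$
Let $\dot x$ and $\dot w$ be the coefficients of $\epsilon$ in $w_{11}$ and $w_{12}$. We have shown that
$$\dot x(f_T;f_T)=O(1),\qquad\dot w(f_T;f_T,f_T)\sim-2\mathfrak c\log T. \tag{5.4}$$

*Step 2: comparison with the recursion.* Take $T=T_0L^n$ with $T_0$ large, and pass to the gauge $(\phi d)^{-1/2}$. For fixed $n$ and $d\to\infty$ we then have $\sigma=O(\epsilon^{1/2})$, and
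$$x=x_n^0+\epsilon\dot x_n+o(\epsilon),\qquad\epsilon^{-1/2}w_3\to y_n^0 .$$
By the proof of Lemma 5.2, $x_n^0\to0$ and $y_n^0\to\mathsf e$. Now compare powers of $\epsilon$ in Proposition 4.6, recalling that $\lambda=1$.

First, $x^0_{n+1}=\mathcal N(x_n^0)$. Since $\mathcal L$ is hyperbolic on $(1,1)$-forms, $x_n^0\to0$ geometrically. Next, the recursion for $w_4$ is contracting, so $\limsup_d\|w_4/\epsilon-\xi_4^*\|\to0$ as $n\to\infty$. Further,
$$\dot x_{n+1}=(\mathcal L+o(1))\dot x_n+Q_2(0;\mathsf e)+o(1).$$
By (5.4), the component of $\dot x_n$ along $\mathsf e_{11}$ is at most a constant times one plus the norm of its contracting component. Hence $\dot x_n$ is bounded, and therefore $\dot x_n\to\xi_2^*$. Finally,
$$\dot w_{n+1}=\big(\mathcal L+O(\|x_n^0\|)\big)\dot w_n+S_{12}(\xi^*)+o(1).$$
Thus $\dot w_n=-cn\,\mathsf e_{12}+o(n)$. Comparing with (5.4) proves the lemma. ∎

We decrease $\varepsilon$ so that $c\ge\mathfrak c\log L$ whenever $|\alpha-1/3|<\varepsilon$.

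## 6 Proofs of main results

For $T_0\in[T_1,LT_1]$, the index $n$ refers to the balanced block of length $T_0L^n$, and $z_n$ is the gauge factor of the following step.

**Proposition 6.1.** *For each sufficiently small $\bar u>0$, the following holds if $\varepsilon$ is small and $d\ge d_0(\alpha,\Phi)$. We have $\beta_c\in(0,\infty)$. At $\beta=\beta_c$, we have $\sigma_n\le u_n\le\bar u$ for all $n$. For all large $n$, uniformly in $T_0$,*
$$
\xi_n=\xi^*+O(u_n^2),\qquad u_{n+1}=\lambda u_n-cu_n^3+O(u_n^4),\qquad z_n=1+O(u_n^3). \tag{6.1}
$$
*Neither $\varepsilon$ nor the constants in (6.1) depend on $\Phi$ or $d$.*

*Proof.* Write $x_n=\ell_{11}(x_n)\mathsf e_{11}+x_n^s$. Put
$$\eta_n=Ku_n^2+2^{-n}\bar\eta,\qquad\epsilon_1=\min\{1,(2\|\bar J\|^2)^{-1}\}.$$
We choose $K$ large and then $\bar\eta,\bar u$ small. Call $n$ *admissible* if
$$
\sigma_n\le u_n\le\bar u,\qquad\|(\xi_n)_3\|\le1,\qquad\|x_n^s\|\le\epsilon_1\eta_n,\qquad|\ell_{11}(x_n)|\le\eta_n .
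$$
Let $\beta$ range over the window of Lemma 5.2. The first three conditions then hold for $n=0$.

*Step 1: only the last condition can fail first.* Suppose $0,\dots,n$ are admissible. Both components of the error in the equation for $x'$ in (4.7) are at most $\epsilon_1\eta_n/8$, and $\eta_{n+1}/\eta_n\in[1/2,2]$. So the first three conditions hold at $n+1$, except possibly $u_{n+1}\le\bar u$.

Let $n_1$ be the first index with $2^{-n_1}\le u_{n_1}^2$. This inequality then persists. Since $u_{k+1}/u_k\in[0.99,1.01]$, at most $1+3\log(1/u_0)$ steps precede $n_1$, and during these steps $u_k\le u_0^{1/2}\le\bar u/2$. For $n_1\le k\le n$ the sequence $\xi_k$ is bounded, so (4.10) gives
$$\|\xi_k-\xi^*\|\le C(2^{n_1-k}+2^{k-n}+u_k^2). \tag{6.2}$$

Take $\varepsilon$ so small that $\lambda-1\le c\bar u^2/8$. Whenever $u_k>\bar u/2$, (4.9) and (6.2) yield
$$u_{k+1}/u_k\le1+C\bar u^2(2^{n_1-k}+2^{k-n}).$$
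Multiplying these bounds from the last index with $u_k\le\bar u/2$ gives $u_{n+1}\le0.51\,\bar u\,e^{C\bar u^2}<\bar u$.

*Step 2: shooting.* Let $\mathcal O_\pm$ be the set of $\beta$ for which $\pm\ell_{11}(x_n)>\eta_n$ at the first non-admissible index. If $\pm\ell_{11}(x_n)=\eta_n$, the strict inequality holds with the same sign at $n+1$, because $L^\alpha\ge8$. Each block depends continuously on $\beta$. Hence $\mathcal O_-$ and $\mathcal O_+$ are disjoint and relatively open.

By Lemma 5.2, they contain the left and right endpoints of the window respectively. So $\beta_*=\sup\mathcal O_-$ belongs to neither, and at $\beta_*$ every $n$ is admissible. Letting $n\to\infty$ in (6.2) and using (4.9) proves (6.1) at $\beta_*$.

*Step 3: $\beta_*=\beta_c$.* The Mecke formula gives $w_{11}(1;1)\le\beta T^{-\alpha}(1+\chi(\beta))$. At $\beta_*$ the left side stays bounded away from zero, so $\chi(\beta_*)=\infty$. By monotonicity, it remains to show that $\chi<\infty$ on $\mathcal O_-$.

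At the first non-admissible index we have $x(\bar J;\bar J)\le-\eta_n/2$ and $\|x\|\le C\eta_n$. Cut $\mathbb R_+$ into blocks of the corresponding length $T$. Let $\mathcal K$ be the operator with kernel $w_{11}(e^{-y\cdot};e^{-y'\cdot})$ on
$$L^2\Big(\frac{y^\alpha\,dy}{\Gamma(\alpha)(1-e^{-y})}\Big).$$
By (2.3) it is Hilbert–Schmidt and depends boundedly on $w_{11}$. Summing over chains of blocks gives
$$\chi\le C_T\sum_{k\ge0}\big\langle e^{-y/(2T)},\ \mathcal K^k\,w_{11}(e^{-y\cdot};1)\big\rangle,$$
and both functions of $y$ in this pairing lie in $L^2$.

For $x=0$ the kernel is symmetric and strictly positive. Since $R*\bar J=1$, it has the positive eigenfunction $\psi_0(y)=(1-e^{-y})/y$ with eigenvalue $1$. By Jentzsch's theorem, this eigenvalue is simple and strictly dominant. The spectral radius of $\mathcal K$ is therefore
$$1+x(\bar J;\bar J)/\|\psi_0\|^2+O(\|x\|^2)<1 .$$
Hence $\chi<\infty$. In particular, $\beta_*=\beta_c$ does not depend on $T_0$. ∎

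If $\alpha>1/3$, put $u_*=\sqrt{(\lambda-1)/c}$. By (6.1), $u_n\in[0.9u_*,1.1u_*]$ for all large $n$, uniformly in $T_0$.

**Proposition 6.2.** *Let $1/3<\alpha<1/3+\varepsilon$ with $\varepsilon$ small. Consider two sequences from Proposition 6.1, possibly with different $\Phi$, $d$ and $T_0$, and possibly shifted in $n$ or reversed. Then $\|Z_n-\hat Z_n\|+|z_n-\hat z_n|\to0$ geometrically, uniformly in the initial scales.*

*Proof.* Define $\delta_k$ by (4.5) with $\sigma=2u_*$. Fix a large $n$ and put $\bar\delta=\sup_{k\ge n}\delta_k$, which is finite by (4.4). Below, "eventually" means for $k\ge n+N$, where $N$ depends only on $\alpha$. The constants $C$ do not depend on $\alpha$.

By (4.10), eventually $\|\xi_k-\hat\xi_k\|\le C\bar\delta$. On $[0.9u_*,1.1u_*]$, the derivative of $\lambda u-cu^3$ is at most $1-1.4\,cu_*^2$. So (4.9) gives, eventually,
$$|u_{k+1}-\hat u_{k+1}|\le(1-cu_*^2)|u_k-\hat u_k|+Cu_*^3\bar\delta .$$
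Hence eventually $|u_k-\hat u_k|\le Cu_*\bar\delta$. By the definition of $\xi$, at these steps
$$\|w_3-\hat w_3\|\le Cu_*\bar\delta,\qquad\|x-\hat x\|+\|w_4-\hat w_4\|\le Cu_*^2\bar\delta .$$

Proposition 4.5, (4.4) and $|z_k-\hat z_k|\le Cu_*\delta_k$ now give
$$\|Z_{k+1}-\hat Z_{k+1}\|\le\tfrac12\|Z_k-\hat Z_k\|+Cu_*\bar\delta .$$
So eventually $\|Z_k-\hat Z_k\|\le Cu_*\bar\delta$. The last line of Proposition 4.6 then gives $\|w_5-\hat w_5\|\le Cu_*^2\bar\delta$ eventually.

Altogether, $\sup_{k\ge n+N}\delta_k\le Cu_*\sup_{k\ge n}\delta_k$. For small $\varepsilon$ we have $Cu_*\le1/2$, and the claim follows by iteration. ∎

Let $\zeta(T)$, $u(T)$ and $Z_T$ denote the gauge, coupling and functional of the balanced block of length $T\ge T_1$ at $\beta_c$.

***Proof of Theorem 2.2.***

*Step 1: the fixed point.* Proposition 6.2, applied to a sequence and its shift, shows that $Z_n$ converges in norm. Applied to other pairs, it shows that
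$$\|Z_T-Z_*\|\to0\qquad(T\to\infty),$$
where $Z_*$ depends only on $\alpha$ and satisfies $Z_*(f,g)=Z_*(g,f)$. By (6.1), its coupling is $u_*(1+O(u_*))$.

*Step 2: the normalization.* The reversed sequence has gauge factors $1/z_n$. So $z_n\to1$ geometrically, by Proposition 6.2. Hence $\zeta(T)-\zeta_\infty(T)\to0$ for a continuous positive function with $\zeta_\infty(LT)=\zeta_\infty(T)$.

Now concatenate three copies of the balanced block of length $T$, and three copies of its reversal. By Proposition 4.5, $a-b\to0$ for $\mathcal B(3T,\zeta(T))$, while $ab=u(3T)^2$ has a positive limit. Thus $\zeta(3T)/\zeta(T)\to1$ and $\zeta_\infty(3T)=\zeta_\infty(T)$. Since $\log3/\log L$ is irrational, $\zeta_\infty$ is a constant $\zeta$. By (4.4), the functional of $\mathcal B(T,\zeta)$ converges to $Z_*$.

*Step 3: convergence of measures.* For bounded non-negative functions,
$$|Z(f,g)-Z(\hat f,\hat g)|\le\tau_{11}(|f-\hat f|;g)+\tau_{11}(\hat f;|g-\hat g|).$$
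So the convergence extends to continuous $f,g$, and the shifts by $1/(2T)$ in $p_v,q_v$ are negligible. The first moments are bounded. Therefore the random measures with distribution functions $\Xi_T=\bar N(T\cdot)/(\zeta dT^\gamma)$ converge in law on $[0,1]$ to a limit $\Xi^f$, with
$$\mathbf Ee^{-g*d\Xi^f(1)}=Z_*(f,g).$$
Replacing $T$ by $AT$ gives convergence on every interval $[0,A]$, together with property 2. Property 3 follows from the symmetry of $Z_*$ and scaling.

*Step 4: continuity.* Fix $0\le t<t+y\le1$. Given the past up to time $Tt$, the next $Ty$ time units form a block in the gauge $\zeta$. Since $J(s+s')\le(ss')^{-\gamma}$, its input is at most $C(1+X(\omega))\,\omega$. Here $X$ is the output of $\mathcal B(Tt,\zeta)$, and $X=0$ if $t=0$. The forest bound, applied to both blocks, gives
$$\limsup_{T\to\infty}\mathbf E\big(\Xi_T(t+y)-\Xi_T(t)\big)^2\le Cy^{2\gamma}.$$
As $2\gamma>1$, the limit measure has no atoms. So the distribution functions converge in law for the locally uniform topology. The labels of the events are independent and uniform, and the law of large numbers yields property 1.

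*Step 5: moments.* Differentiating $Z_*$ gives property 4, with $m_1=w_{11}(1;1)$ and
$$m_2=w_{12}(1;1,1)=w_{21}(1,1;1)=u_*\big(\mathsf e_{12}(1;1,1)+O(u_*)\big)>0 .$$
By Lemma 5.3, $u_*^2\sim(3\alpha-1)/(4\mathfrak c)$ as $\alpha\downarrow1/3$. ∎

***Proof of Theorem 2.3.*** By (6.1), $u(T)\asymp T^{1-3\Delta}$ if $\alpha<1/3$ and $u(T)\asymp(\log T)^{-1/2}$ if $\alpha=1/3$. In both cases $\sum u_n^3<\infty$, so $\zeta(T)\asymp1$. We use the gauge $z=\zeta(T)u(T)$ and put $\Theta_T=zT^\gamma$. These constants have the stated order, and $\Theta_{LT}/\Theta_T\to L^{2\alpha}$.

The solution of (2.1) is continuous and self-similar with exponent $2\alpha$. As in the preceding proof, it therefore suffices to show that the functional of $\mathcal B(T,z)$ satisfies
$$Z(f,g)\to e^{-f*V(1)}$$
for non-negative $f,g\in C^1[0,2]$, where $V$ solves (2.2).

Fix a power $k$ of $L$ and put $a_k=k^{3\Delta-1}$. Let $Z^\circ$ be the functional of $\mathcal B(T/k,z)$. By (6.1), the forms $\tau_{mn}$ of this block with $m+n\le40$ are bounded in $T$, and as $T\to\infty$,
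$$\tau_{11}\to\mathsf R,\qquad\tau_{12}\to a_k\mathsf e_{12},\qquad\tau_{21}\to0,\qquad\limsup\|\tau_{13}\|\le Ca_k^2.$$
Two paths from seeds to targets are either disjoint, or both seeds reach a common target. So (A.2) gives
$$0\le Z^\circ(F_1+F_2,G)-Z^\circ(F_1,G)Z^\circ(F_2,G)\le\tau_{21}(F_1,F_2;G).$$
Take $F_1=sF$, differentiate in $F_2$ at zero in the direction $F$, and integrate over $s\in[0,1]$. This shows that $Z^\circ(F,G)$ is within $\tau_{21}(F,F;G)$ of $\exp\{D_fZ^\circ(0,G)F\}$. Moreover,
$$-D_fZ^\circ(0,G)F=\tau_{11}(F;G)-\tfrac12\tau_{12}(F;G,G)+O\big(\tau_{13}(F;G,G,G)\big). \tag{6.3}$$

The function $V_k=k^{-\Delta}V(\cdot/k)$ solves $V_k=R*(g^k-a_kV_k^2/2)$, where $g^k=k^{-\gamma}g(\cdot/k)$. Use (2.4) with $k$ copies and the deterministic measure $\tilde X(ds)=V_k(i'-s)\mathbf 1_{s<i'}\,ds$. Then $\|G\|\le Ck^{-\Delta}$, and by Lemma 3.1 the function $V^i=V_k(i'+\cdot)$ solves
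$$V^i=R*\big(G-a_k(V^i)^2/2\big).$$
Consequently,
$$F*V^i(1)=\mathsf R(F;G)-\tfrac12a_k\mathsf e_{12}(F;G,G)+O(a_k^2k^{-3\Delta}\|F\|). \tag{6.4}$$

Telescoping as in (2.5) gives
$$Z(f,g)-e^{-f*V(1)}=\sum_{i<k}\mathbf E\Big[e^{-\mathcal E}\Big(Z^\circ(F,G)-e^{-F*V^i(1)}\Big)\Big].$$
By the tree bounds, $\mathbf E\|F\|^2$ is bounded in $T$ and $\limsup_T\mathbf E\|F\|\le Ck^{-\Delta}$. So (6.3) and (6.4) yield
$$\limsup_{T\to\infty}\big|Z(f,g)-e^{-f*V(1)}\big|\le Ca_k^2k^{1-4\Delta}=Ck^{-\alpha}.$$
Letting $k\to\infty$ completes the proof. ∎

## Appendix: Standard facts

**(A.1) Poisson differentiation.** If $P$ is a Poisson variable with mean $p$ and $\Psi$ has polynomial growth, then
$$\partial_p\mathbf E\Psi(P)=\mathbf E[\Psi(P+1)-\Psi(P)].$$
We apply this to the seeds and targets, conditionally on the graph. Differentiation under the remaining expectation is justified because $\sum_v(1+\theta_v)$ has all moments on bounded intervals.

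**(A.2) Harris and van den Berg–Kesten inequalities** [8, Chapter 2]. For finitely many independent Bernoulli variables, increasing functions are positively correlated. The probability that several increasing events occur disjointly is at most the product of their probabilities.

Both inequalities pass to a block, including its seeds and targets. Discretize $(t,\theta)$ to obtain a finite independent site-bond model. This model converges to the finite Poisson graph, and the weighted counts used above are uniformly integrable. In particular, the expected weighted number of families of terminals joined by vertex-disjoint trees is at most the product of the corresponding forms $\tau_{mn}$.

**(A.3) The resolvent.** The kernel $h$ is a completely monotone probability density. So $1-\hat h$, where $\hat h$ is its Laplace transform, is a complete Bernstein function, and its reciprocal is a Stieltjes function [15, Theorems 6.2 and 7.3]. Hence $r=\sum_{k\ge1}h^{*k}$ is completely monotone. Since $1-\hat h(y)\sim\Gamma(1-\alpha)y^\alpha$ as $y\downarrow0$, Karamata's theorem and the monotone density theorem give
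$$r(t)\sim R(t)\quad(t\to\infty),\qquad r(t)\le C(1+t)^{\alpha-1}.$$

## References

1. E. Abi Jaber. Weak existence and uniqueness for affine stochastic Volterra equations with $L^1$-kernels. *Bernoulli* 27 (2021).
2. M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).
3. A. C. Barato and H. Hinrichsen. Nonequilibrium phase transition in a spreading process on a timeline. arXiv:0810.5491.
4. P. M. Bleher and Ya. G. Sinai. Critical indices for Dyson's asymptotically-hierarchical models. *Comm. Math. Phys.* 45 (1975).
5. P. Brémaud and L. Massoulié. Stability of nonlinear Hawkes processes. *Ann. Probab.* 24 (1996).
6. D. C. Brydges, P. K. Mitter and B. Scoppola. Critical $(\Phi^4)_{3,\epsilon}$. *Comm. Math. Phys.* 240 (2003).
7. S. Delattre, N. Fournier and M. Hoffmann. Hawkes processes on large networks. *Ann. Appl. Probab.* 26 (2016).
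8. G. Grimmett. *Percolation*, 2nd ed. Springer, 1999.
9. H. Hinrichsen. Non-equilibrium phase transitions with long-range interactions. arXiv:cond-mat/0702169.
10. T. Hutchcroft. Critical long-range percolation I, II, III. arXiv:2508.18807, 2508.18808, 2508.18809.
11. T. Jaisson and M. Rosenbaum. Limit theorems for nearly unstable Hawkes processes. *Ann. Appl. Probab.* 25 (2015).
12. T. Jaisson and M. Rosenbaum. Rough fractional diffusions as scaling limits of nearly unstable heavy tailed Hawkes processes. *Ann. Appl. Probab.* 26 (2016).
13. A. Jiménez-Dalmaroni. Directed percolation with incubation times. arXiv:cond-mat/0603151.
14. P. Jusselin and M. Rosenbaum. No-arbitrage implies power-law market impact and rough volatility. *Math. Finance* 30 (2020).
15. R. Schilling, R. Song and Z. Vondraček. *Bernstein Functions*, 2nd ed. De Gruyter, 2012.
16. G. Slade. Critical exponents for long-range $O(n)$ models below the upper critical dimension. *Comm. Math. Phys.* 358 (2018).
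17. G. Szymanski and W. Xu. Mean-field limits for nearly unstable Hawkes processes. arXiv:2501.11648.
18. W. Xu. Scaling limit theorems for multivariate Hawkes processes and stochastic Volterra equations with measure kernel. arXiv preprint, December 2024.
19. L. Zhu. Central limit theorem for nonlinear Hawkes processes. *J. Appl. Probab.* 50 (2013).
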